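\documentclass[11pt,oneside,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\RCD}{\mathsf{RCD}}
\DeclareMathOperator{\CD}{\mathsf{CD}}
\DeclareMathOperator{\Ent}{\mathsf{Ent}}
\DeclareMathOperator{\He}{\mathsf{He}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[A short proof of H\"older continuity and non-branching]{A short proof of
H\"older continuity of tangent cones and non-branching in RCD(K,N) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Deng's theorem that, in an $\RCD(K,N)$ space, small balls
centred in the interior of any geodesic vary H\"older continuously in pointed
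Gromov-Hausdorff distance. For limit geodesics in Ricci limit spaces this is due to
Colding-Naber. The proof rests on one observation: multiplying a heat kernel by the
exponential of a distance function moves it along the geodesic, up to a small error in
relative entropy. Non-branching follows from the same observation in a few lines. We
use standard heat flow inequalities and volume comparison, and need no Hessians, flows
of vector fields, segment inequality or induction on scales.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper gives a short proof of the theorems of Deng \cite{D25} on geodesics in
$\RCD(K,N)$ spaces, which extend and strengthen the work of Colding-Naber \cite{CN12}.
The main result has a version for balls and a version for tangent cones. We state both
with the same hypotheses, and the same dependence of the constants, as in
\cite[Theorems 1.1 and 1.2]{D25}.

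\begin{thm}[H\"older continuity of small balls]\label{main}
For every $N\in(1,\infty)$ there are $C(N),r_0(N)>0$ such that the following holds with
$\alpha=\frac1{3N+7}$. Let $\gamma:[0,\ell]\to X$ be a unit speed geodesic in an
$\RCD(K,N)$ space $(X,d,m)$, where $K\in\mathbb R$, and put
$K'=\max\{-\frac{K}{N-1},1\}^{1/2}$ and $\ell'=\min\{\ell,1\}$. If $\delta>0$,
$\delta\ell<s<t<\ell-\delta\ell$ and $0<r<r_0\delta\ell'/K'$, then
\[
d_{pGH}\Big(\big(B_r(\gamma(s)),\gamma(s)\big),\big(B_r(\gamma(t)),\gamma(t)\big)\Big)
\le \frac{CK'}{\delta\ell'}\,r\,|s-t|^{\alpha}.
\]
\end{thm}

Tangent cones at two points $x_1,x_2$ are said to come from the \emph{same sequence of
rescalings} if they are the pointed limits of $(X,d/r_j,x_1)$ and $(X,d/r_j,x_2)$ for
one sequence $r_j\downarrow0$.

\begin{thm}[H\"older continuity of tangent cones]\label{cones}
In the setting of Theorem \ref{main}, let $(Y_s,y_s)$ and $(Y_t,y_t)$ be tangent cones
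at $\gamma(s)$ and $\gamma(t)$ from the same sequence of rescalings. Then for every
$r>0$,
\[
d_{pGH}\Big(\big(B_r(y_s),y_s\big),\big(B_r(y_t),y_t\big)\Big)
\le \frac{CK'}{\delta\ell'}\,r\,|s-t|^{\alpha}.
\]
\end{thm}

The estimate behind these theorems also gives \cite[Theorem 1.3]{D25}.

\begin{thm}[Non-branching]\label{nobranch}
Every $\RCD(K,N)$ space with $K\in\mathbb R$ and $N\in(1,\infty)$ is non-branching: two
constant speed geodesics $[0,1]\to X$ that agree on $[0,a]$ for some $a>0$ are equal.
\end{thm}

Colding-Naber proved H\"older continuity on manifolds, and hence along limit geodesics
in Ricci limit spaces. Before \cite{D25}, branching had not been ruled out even for
Ricci limits, and one worked with the essential non-branching property of Rajala-Sturm
\cite{RS14}. The method of \cite{CN12} was refined by Kapovitch-Li \cite{KL18} to
include the measure, and was recently adapted to Ricci flow limit spaces by Li-Wang
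\cite{LW26}. Under an additional upper curvature bound, Kapovitch-Kell-Ketterer
\cite[Theorem 7.1]{KKK22} have a direct argument for continuity of tangent cones. For
general $\RCD(K,N)$ spaces, Deng's is the only earlier proof we know of. The exponent
computed in its 2020 arXiv version is $\frac1{2N(2N+1)}$, and ours is larger when
$N\ge\frac32$.

Theorem \ref{main} implies that the regular set has almost everywhere constant
dimension, first proved for $\RCD$ spaces by Bru\`e-Semola \cite{BS20}, and that its top
dimensional part is weakly convex. We have nothing to add to these deductions, for which
see \cite{CN12} and \cite[Section 6]{D25}.

\subsection{Outline of Paper and Proof}

In \cite{CN12} and \cite{D25}, one ball is carried to the other by the gradient flow of
the distance from an endpoint of $\gamma$. The distortion is controlled by an $L^2$
bound for the Hessian of a smoothed distance function, through the segment inequality.
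That bound is available only near $\gamma$, so one must also show that most of the ball
stays near $\gamma$ as it flows. Colding-Naber do this by an induction on the radius
that starts from smoothness. Deng develops a second order formula along Regular
Lagrangian flows, constructs special geodesics by inductions in time and radius followed
by limiting and gluing, and then proves non-branching to reach all geodesics.

We never differentiate the distance between two moving points. We represent a point $x$
by its heat kernel measure $\mu^x_\tau$ and compare these measures in Hellinger
distance. Let $\gamma$ run from $p$ to $q$, and let $\omega$ be the distance between the
centres of the two balls. There are three steps.

\begin{itemize}[leftmargin=0.5cm]
\item In $\mathbb R^n$, multiplying $\mu^x_t$ by $z\mapsto e^{\omega z_1/2t}$ and
normalizing translates it by $\omega$ in the first coordinate. Replacing $z_1$ by a
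$1$-Lipschitz function $b$ defines a Markov kernel $T$ on any $\RCD$ space. The
log-Harnack inequality and Gaussian concentration are both sharp in $\mathbb R^n$, and
when they are added their leading terms cancel. The result is that $T\mu^x_\tau$ is
close to $\mu^y_{\tau+t}$ whenever $d(x,y)\le\omega$ and the heat flow of $b$ increases
by almost $\omega$ from $x$ to $y$. This is done in Section \ref{sec3}.

\item Take $b$ to be the distance from $p$. By Laplacian comparison, the condition above
holds when the broken geodesic through $p,x,y,q$ is almost minimizing. Such pairs
$(x,y)$ can be found with $x$ near any given point of the first ball. This is done in
Section \ref{sec4}.

\item A Markov kernel cannot increase Hellinger distance, and the distance of $X$ can be
recovered, up to a small error, by summing Hellinger distances along chains. So
$d(y,y')$ is at most slightly larger than $d(x,x')$ for any two such pairs. Exchanging
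$p$ and $q$ gives the opposite inequality and proves Theorem \ref{main}. This is done in
Section \ref{sec5}.
\end{itemize}

The estimate in the first step holds for \emph{every} pair $(x,y)$, including the pair
of centres. This is why no separate argument is needed to keep the ball near $\gamma$,
and why all geodesics are treated at once. It also excludes branching, since one measure
$T\delta_x$ cannot be close to two heat kernels that concentrate at different points.
That argument is in Section \ref{sec6} and does not depend on Section \ref{sec5}.

\subsection{Acknowledgements}

Several ideas used here are borrowed. Smoothing distance functions by the heat flow, the
integral excess estimate behind Lemma \ref{dense}, and matching points by sliding them
along geodesics towards an endpoint all come from \cite{CN12}; their $\RCD$ versions are
in \cite{MN19,D25}. The kernel $T$ is a Doob transform of the heat kernel, modelled on
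the Cameron-Martin formula. Such transforms underlie the entropic interpolations used on
$\RCD$ spaces by Gigli-Tamanini \cite{GT21}. Entropy was used as an obstruction to
branching in \cite{RS14}. Representing points by heat kernels goes back to
B\'erard-Besson-Gallot \cite{BBG94}; see \cite{GM14} for the Wasserstein version and
\cite{CK26} for the Fisher metric, the infinitesimal form of the Hellinger distance, in
Ricci flow. Everything in Section \ref{sec2} is known, and Lemma \ref{converse} is a
standard inequality of Cram\'er-Rao type. What we believe to be new is Proposition
\ref{tilt} and its use in comparing distances.

\section{Preliminaries}\label{sec2}

\subsection{Curvature-dimension condition and conventions}

An $\RCD(K,N)$ space is an infinitesimally Hilbertian $\CD(K,N)$ space
\cite{S06,AGS14,G15}. As usual we assume that $m$ has full support, so that $X$ is
proper and geodesic. Geodesics are minimizing. The $\RCD(K,N)$ condition implies the
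conditions $\RCD^*(K,N)$ and $\RCD(K,\infty)$, under which the heat flow results below
were proved. It persists when $K$ is decreased, and $(X,d/L,m)$ is an $\RCD(KL^2,N)$
space for $L>0$.

\emph{Except in the proofs of Theorems \ref{main}--\ref{nobranch}, where we rescale, $X$
is an $\RCD(-1,N)$ space.} The letters $c$ and $C$ denote positive constants that depend
only on $N$ and may change from line to line. We write $d_x=d(x,\cdot)$. The
Bishop-Gromov inequality \cite[Theorem 2.3]{S06} gives
\begin{equation}\label{BG}
m(B_\rho(x))\ge c\,(\rho/R)^N\,m(B_R(x))\qquad\text{for }0<\rho\le R\le5.
\end{equation}

Balls carry the restriction of $d$. A \emph{correspondence} between metric spaces $A$
and $A'$ is a subset of $A\times A'$ that projects onto both factors. Its
\emph{distortion} is the supremum of $|d(x,x')-d(y,y')|$ over its elements
$(x,y),(x',y')$. We take $d_{pGH}$ to be half the infimal distortion of a correspondence
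containing the pair of base points. The other usual definitions agree with this one up
to a universal factor. Any two pointed balls of radius $r$ have $d_{pGH}\le r$.

\subsection{Relative entropy and Hellinger distance}

For Borel probability measures $\mu,\nu$ on $X$, let
$\Ent(\mu|\nu)=\int\log\frac{d\mu}{d\nu}\,d\mu$ if $\mu\ll\nu$, and
$\Ent(\mu|\nu)=\infty$ otherwise. Equivalently,
\begin{equation}\label{DV}
\Ent(\mu|\nu)=\sup\Big\{\int F\,d\mu-\log\int e^F\,d\nu\;:\;F\text{ bounded and Borel}\Big\}.
\end{equation}
By \eqref{DV} and Jensen's inequality, $\Ent$ is jointly convex under arbitrary
mixtures. If $\mu=g\xi$ and $\nu=h\xi$ for some measure $\xi$, their \emph{Hellinger
distance} is $\He(\mu,\nu)=\|\sqrt g-\sqrt h\|_{L^2(\xi)}$. It does not depend on $\xi$
and is a metric.

A \emph{Markov kernel} $T$ is a measurable family $(T^x)_{x\in X}$ of probability
measures. It acts on measures by $T\mu=\int T^x\,d\mu(x)$. We use two classical
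consequences of Jensen's inequality:
\begin{equation}\label{info}
\He(\mu,\nu)^2\le\Ent(\mu|\nu),\qquad \He(T\mu,T\nu)\le\He(\mu,\nu).
\end{equation}

\subsection{Heat flow estimates}

Let $H_t=e^{t\Delta}$ be the heat semigroup and let $\mu^x_t$ be the heat kernel
measure, with $\mu^x_0=\delta_x$. It is a probability measure defined for every
$x\in X$, and $\mu^x_{\tau+t}=\int\mu^u_t\,d\mu^x_\tau(u)$; see \cite[Section 6]{AGS14}.
We always use the pointwise version $H_tf(x)=\int f\,d\mu^x_t$. The next theorem lists
the estimates that we quote.

\begin{thm}[Standard heat flow inequalities]\label{heat}
For all $x,y\in X$, $t>0$ and $0<r\le1$,
\begin{align}
\Ent(\mu^y_t|\mu^x_t)&\le e^{2t}\,\frac{d(x,y)^2}{4t},\label{logH}\\
\He(\mu^x_t,\mu^y_t)&\le e^{t}\,\frac{d(x,y)}{\sqrt{8t}},\label{hell}\\
W_2(\mu^x_t,\mu^y_t)&\le e^{t}\,d(x,y),\label{contr}\\
H_t(d_y^2)(x)&\le e^{t}\big(d(x,y)^2+2Nt\big),\label{moment}\\
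\frac{d\mu^x_{r^2}}{dm}&\ge\frac{c}{m(B_r(x))}\quad\text{on }B_{5r}(x).\label{lower}
\end{align}
\end{thm}

Here $W_2$ is the quadratic Wasserstein distance. To match these with their sources, put
$I=\int_0^te^{-2u}\,du\ge te^{-2t}$.
\begin{itemize}[leftmargin=0.5cm]
\item Wang's log-Harnack inequality \cite{W10}, proved for $\RCD$ spaces in
\cite[Lemma 4.6]{AGS15}, says that $H_tF(y)\le\log H_t(e^F)(x)+d(x,y)^2/(4I)$ for
bounded Borel $F$. By \eqref{DV} this gives \eqref{logH}.
\item Luise-Savar\'e \cite[Section 5]{LS21} prove
$\He(\mu^x_t,\mu^y_t)\le d(x,y)/\sqrt{8I}$, which gives \eqref{hell}. It is the
integrated form of the gradient bound $2I|\nabla H_tf|^2\le H_t(f^2)$.
\item Erbar-Kuwada-Sturm \cite[Theorem 3]{EKS15} prove
\[
W_2(\mu^x_t,\mu^y_s)^2\le e^{\kappa}d(x,y)^2+2N\,\frac{e^\kappa-1}{\kappa}\,(\sqrt t-\sqrt s)^2,
\qquad \kappa=\tfrac23\big(t+\sqrt{ts}+s\big).
\]
Taking $s=t$ gives \eqref{contr}. Letting $s\to0$ gives \eqref{moment}, which is an
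integrated form of Laplacian comparison.
\item The Gaussian lower bound of \cite[Theorem 1.2]{JLZ16} says that the density of
$\mu^x_t$ at $y$ is at least $c\,m(B_{\sqrt t}(x))^{-1}\exp(-d(x,y)^2/3t-Ct)$. This
gives \eqref{lower}.
\end{itemize}

We also need the concentration property of heat kernels. It is classical (see
\cite[Chapter 5]{BGL14}), and we recall its proof.

\begin{lem}[Gaussian concentration]\label{conc}
If $f$ is bounded and $L$-Lipschitz, then for all $x\in X$ and $t>0$,
\[
\log H_t(e^f)(x)\le H_tf(x)+te^{2t}L^2,\qquad \Var_{\mu^x_t}(f)\le2te^{2t}L^2.
\]
\end{lem}

\begin{proof}
By truncation and dominated convergence we may assume that $f$ has bounded support. The
functions $f_u=H_{t-u}f$, $0\le u\le t$, are uniformly bounded, and they are
$e^tL$-Lipschitz by \eqref{contr}. For $u<t$ we have $\partial_uf_u=-\Delta f_u$ in
$L^2(m)$, and the chain rule gives
$\Delta(e^{f_u}-1)=e^{f_u}(\Delta f_u+|\nabla f_u|^2)$. So
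$\psi_u=H_u(e^{f_u})=1+H_u(e^{f_u}-1)$ satisfies
\[
\partial_u\psi_u=H_u\big(e^{f_u}|\nabla f_u|^2\big)\le e^{2t}L^2\psi_u,
\]
where the derivative is taken in $L^2(m)$. By Gronwall's lemma,
$\psi_t\le\exp(te^{2t}L^2)\,\psi_0$ almost everywhere, and hence everywhere by
continuity. This is the first inequality. For the second, apply it to $\varepsilon f$
and compare the terms of order $\varepsilon^2$.
\end{proof}

\section{Comparison of heat kernels}\label{sec3}

\subsection{Tilted heat kernels}

Given a bounded $1$-Lipschitz function $b$ and numbers $\omega,t>0$, define a Markov
kernel by
\begin{equation}\label{defT}
T^x=\frac{e^{\lambda b}\,\mu^x_t}{H_t(e^{\lambda b})(x)},\qquad\lambda=\frac{\omega}{2t}.
\end{equation}

\begin{prop}[Tilting moves the heat kernel]\label{tilt}
Let $\tau\ge0$ and $\sigma=\tau+t$. For all $x,y\in X$ with $d(x,y)\le\omega$,
\[
\Ent(\mu^y_\sigma\,|\,T\mu^x_\tau)\le
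\frac{\omega}{2t}\Big(e^{2\sigma}\omega+H_\sigma b(x)-H_\sigma b(y)\Big).
\]
\end{prop}

\begin{proof}
Let $u,v\in X$. By \eqref{defT}, and then by \eqref{logH} and Lemma \ref{conc},
\begin{align*}
\Ent(\mu^v_t|T^u)&=\Ent(\mu^v_t|\mu^u_t)-\lambda H_tb(v)+\log H_t(e^{\lambda b})(u)\\
&\le e^{2t}\,\frac{d(u,v)^2+\omega^2}{4t}+\frac{\omega}{2t}\big(H_tb(u)-H_tb(v)\big).
\end{align*}
Integrate in $(u,v)$ against an optimal coupling of $\mu^x_\tau$ and $\mu^y_\tau$. The
measures $\mu^v_t$ and $T^u$ average to $\mu^y_\sigma$ and $T\mu^x_\tau$. The numbers
$H_tb(u)$ and $H_tb(v)$ average to $H_\sigma b(x)$ and $H_\sigma b(y)$. By
\eqref{contr}, the average of $d(u,v)^2+\omega^2$ is at most $2e^{2\tau}\omega^2$. Joint
convexity of $\Ent$ finishes the proof.
\end{proof}

\subsection{Recovering distance from Hellinger distance}

The next lemma is a converse to \eqref{hell}. It is essential that the same constant
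$\sqrt{8t}$ appears in both.

\begin{lem}\label{converse}
If $t>0$ and $\He(\mu^x_t,\mu^y_t)\le D<1$, then every bounded $1$-Lipschitz function
$f$ satisfies
\[
|H_tf(x)-H_tf(y)|\le e^t\sqrt{8t}\,\frac{D}{1-D}.
\]
\end{lem}

\begin{proof}
Call the left side $A$, and add a constant to $f$ so that $H_tf(x)=-H_tf(y)$. Under each
of $\mu^x_t=gm$ and $\mu^y_t=hm$, the function $f$ has mean $\pm A/2$. By Lemma
\ref{conc}, its $L^2$ norm under either measure is at most $e^t\sqrt{2t}+A/2$. By
Cauchy-Schwarz,
\[
A=\Big|\int f\,(\sqrt g+\sqrt h)(\sqrt g-\sqrt h)\,dm\Big|
\le\big(\|f\|_{L^2(\mu^x_t)}+\|f\|_{L^2(\mu^y_t)}\big)D\le\big(e^t\sqrt{8t}+A\big)D.\qedhere
\]
\end{proof}

\section{Estimates on the heat flow of distance and excess functions}\label{sec4}

By \eqref{moment} and Jensen's inequality, $H_td_z(x)\le e^{t/2}(d_z(x)^2+2Nt)^{1/2}$
for all $x,z\in X$. For $0<t\le1$ this gives
\begin{align}
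H_td_z(x)&\le d_z(x)+Ct&&\text{if }\tfrac12\le d_z(x)\le4,\label{lap}\\
|H_tf(x)-f(x)|&\le H_td_x(x)\le C\sqrt t&&\text{if $f$ is $1$-Lipschitz}.\label{smooth}
\end{align}

In this section and the next we fix $0<\omega\le1$ and a unit speed geodesic
$\gamma:[-1,1+\omega]\to X$, and we write
\[
p=\gamma(-1),\qquad o=\gamma(0),\qquad o'=\gamma(\omega),\qquad q=\gamma(1+\omega).
\]
The \emph{excess} of a point $x$, and that of a pair $(x,y)$, are the nonnegative numbers
\[
e(x)=d(p,x)+d(x,q)-d(p,q),\qquad e(x,y)=d(p,x)+d(x,y)+d(y,q)-d(p,q).
\]
From now on, $T$ is the kernel \eqref{defT} for the function $b=\min\{d_p,2+\omega\}$.
It depends only on $p$, $\omega$ and $t$.

\begin{lem}[Transport along pairs of small excess]\label{transport}
Let $t>0$, $\tau\ge0$ and $\sigma=\tau+t\le1$. If $x\in B_{1/2}(o)$ and $d(x,y)=\omega$,
then
\[
\He(\mu^y_\sigma,T\mu^x_\tau)^2\le C\,\frac{\omega}{t}\,\big(e(x,y)+\sigma\big).
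\]
\end{lem}

\begin{proof}
Since $d(p,q)=2+\omega$, we have $d(p,q)-d_q\le b\le d_p$ on $X$. Both $d_p(x)$ and
$d_q(y)$ lie in $[\frac12,4]$, so \eqref{lap} gives
\[
H_\sigma b(x)-H_\sigma b(y)\le H_\sigma d_p(x)+H_\sigma d_q(y)-d(p,q)\le e(x,y)-\omega+C\sigma.
\]
Insert this in Proposition \ref{tilt}, and use $(e^{2\sigma}-1)\omega\le C\sigma$ and
\eqref{info}.
\end{proof}

\begin{lem}[Density of points of small excess]\label{dense}
There is $C_0(N)$ such that for $0<\rho\le r\le1$ and $z\in B_{4r}(o)$, some
$x\in B_\rho(z)$ has $e(x)\le C_0(r/\rho)^Nr^2$.
\end{lem}

\begin{proof}
Since $e(o)=0$, applying \eqref{lap} to $d_p$ and $d_q$ gives
$\int e\,d\mu^o_{r^2}\le Cr^2$. We have $B_\rho(z)\subset B_{5r}(o)$ and
$B_r(o)\subset B_{5r}(z)$, so \eqref{lower} and \eqref{BG} give
$\mu^o_{r^2}(B_\rho(z))\ge c(\rho/r)^N$. As $e\ge0$, its $\mu^o_{r^2}$-average over
$B_\rho(z)$ is at most $C(r/\rho)^Nr^2$.
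\end{proof}

\section{Gromov-Hausdorff approximation}\label{sec5}

We keep the notation of Section \ref{sec4}. Fix $0<r\le\frac1{10}$ and set
\[
\theta=\omega^{1/(3N+7)},\qquad
R=\big\{(x,y)\in X\times X\;:\;d(x,y)=\omega,\ \ e(x,y)\le C_0\theta^{-3N}r^2\big\}.
\]
Clearly $(o,o')\in R$. Moreover,
\begin{equation}\label{net}
\text{for every $z\in B_{4r}(o)$ there is $(x,y)\in R$ with $d(x,z)<\theta^3r$.}
\end{equation}
Indeed, take $x$ from Lemma \ref{dense} with $\rho=\theta^3r$. Then $x\in B_{1/2}(o)$,
so $d(x,q)>\omega$. The point $y$ at distance $\omega$ from $x$ on any geodesic from $x$
to $q$ has $e(x,y)=e(x)$.

\subsection{Proof of main lemma}

\begin{lem}[Main lemma]\label{mainlemma}
There are $\theta_0(N),C_1(N)>0$ with the following property. If $\theta\le\theta_0$,
and $(x,y),(x',y')\in R$ satisfy $x,x'\in B_{2r}(o)$, then
\[
d(y,y')\le d(x,x')+C_1\theta r.
\]
\end{lem}

\begin{proof}
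Take $\tau=\theta^2r^2$ and $t=\theta^3r^2$, so that $\sigma=\tau+t=(1+\theta)\tau$. For
every $(u,v)\in R$ with $u\in B_{5r}(o)$, Lemma \ref{transport} gives
\begin{equation}\label{error}
\He(\mu^v_\sigma,T\mu^u_\tau)^2\le
C\,\frac{\theta^{3N+7}}{\theta^3r^2}\,\theta^{-3N}r^2=C\theta^4.
\end{equation}

A geodesic from $x$ to $x'$ lies in $B_{4r}(o)$. Divide it into
$k=\lceil\theta^{-2}\rceil$ pieces of equal length $a=d(x,x')/k\le4\theta^2r$. Applying
\eqref{net} at the interior division points, we obtain pairs $(x_i,y_i)\in R$,
$0\le i\le k$, with
\[
(x_0,y_0)=(x,y),\quad(x_k,y_k)=(x',y'),\quad x_i\in B_{5r}(o),\quad
d(x_{i-1},x_i)\le a+2\theta^3r.
\]
We use the triangle inequality and \eqref{error}, then \eqref{info}, and then
\eqref{hell}:
\begin{align*}
\He(\mu^{y_{i-1}}_\sigma,\mu^{y_i}_\sigma)
&\le\He(T\mu^{x_{i-1}}_\tau,T\mu^{x_i}_\tau)+C\theta^2
\le\He(\mu^{x_{i-1}}_\tau,\mu^{x_i}_\tau)+C\theta^2\\
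&\le e^\tau\,\frac{a+2\theta^3r}{\sqrt{8\tau}}+C\theta^2
\le\frac{a}{\sqrt{8\tau}}+C\theta^2=:D.
\end{align*}
Note that $D\le C\theta$, so $D\le\frac12$ if $\theta_0$ is small.

Let $f=\min\{d_y,d(y,y')\}$. By Lemma \ref{converse},
\[
|H_\sigma f(y_i)-H_\sigma f(y_{i-1})|
\le\frac{e^\sigma\sqrt{1+\theta}}{1-D}\,\sqrt{8\tau}\,D
\le(1+C\theta)(a+C\theta^3r)\le a+C\theta^3r.
\]
Summing over $i$ and using $k\le2\theta^{-2}$, we get
$H_\sigma f(y')-H_\sigma f(y)\le d(x,x')+C\theta r$. By \eqref{smooth},
$|H_\sigma f-f|\le C\theta r$. Since $f(y')-f(y)=d(y,y')$, the lemma follows.
\end{proof}

\subsection{Proof of main theorem}

We first prove the theorem in the present normalization.

\begin{thm}\label{normalized}
For $0<r\le\frac1{10}$ and $0<\omega\le1$,
\[
d_{pGH}\big((B_r(o),o),(B_r(o'),o')\big)\le Cr\,\omega^{1/(3N+7)}.
\]
\end{thm}

\begin{proof}
The right side is $C\theta r$ and the left side is at most $r$. So we may assume that
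$\theta\le\theta_0$ and $(C_1+1)\theta\le1$.

Replacing $\gamma$ by $u\mapsto\gamma(\omega-u)$ exchanges $p$ with $q$, exchanges $o$
with $o'$, and transposes $R$. Hence \eqref{net} and Lemma \ref{mainlemma} also hold
with the two coordinates exchanged and $o'$ in place of $o$. In particular, the set
\[
R_0=R\cap\big(B_{2r}(o)\times B_{2r}(o')\big)
\]
has distortion at most $C_1\theta r$. Let $S$ consist of those
$(z,w)\in B_r(o)\times B_r(o')$ for which
\[
d(z,x)+d(w,y)\le(C_1+2)\theta r\quad\text{for some }(x,y)\in R_0.
\]
Then $S$ contains $(o,o')$ and has distortion at most $(3C_1+4)\theta r$.

It remains to check that $S$ is a correspondence. Given $z\in B_r(o)$, choose
$(x,y)\in R$ by \eqref{net}. Lemma \ref{mainlemma}, applied to $(x,y)$ and $(o,o')$,
gives
\[
d(y,o')\le d(x,o)+C_1\theta r<r+(C_1+1)\theta r\le2r.
\]
So $(x,y)\in R_0$, and a geodesic from $y$ to $o'$ contains a point $w\in B_r(o')$ with
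$d(w,y)\le(C_1+1)\theta r$. Then $(z,w)\in S$. Thus $S$ projects onto $B_r(o)$, and by
symmetry onto $B_r(o')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $r_0=1/(10\sqrt N)$ and $L=\delta\ell'/(K'\sqrt N)$. The hypotheses force
$\delta<\frac12$. Therefore
\[
L\le\min\{\delta\ell,1\},\qquad r<L/10,\qquad KL^2\ge-(N-1)(K'L)^2\ge-1.
\]
In particular, $(X,d/L,m)$ is an $\RCD(-1,N)$ space. Let $\omega=(t-s)/L$. If
$\omega\le1$, apply Theorem \ref{normalized} in this space, with radius $r/L$, to the
geodesic $u\mapsto\gamma(s+Lu)$, $u\in[-1,1+\omega]$. Scaling back gives
\[
d_{pGH}\Big(\big(B_r(\gamma(s)),\gamma(s)\big),\big(B_r(\gamma(t)),\gamma(t)\big)\Big)
\le Cr\Big(\frac{t-s}{L}\Big)^{\alpha}.
\]
If $\omega>1$, the same bound holds because the left side is at most $r$. Finally,
$L^{-\alpha}\le L^{-1}=\sqrt NK'/(\delta\ell')$.
\end{proof}

\section{Applications}\label{sec6}

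\subsection{Non-branching}

Only the case $\tau=0$ of Lemma \ref{transport} is needed here.

\begin{proof}[Proof of Theorem \ref{nobranch}]
Suppose that two distinct geodesics agree on an initial interval, and consider the
largest such interval. Scale up the metric, reparametrize and restrict. We may then
assume that $X$ is an $\RCD(-1,N)$ space with unit speed geodesics
$\gamma_1,\gamma_2:[-1,2]\to X$ that agree on $[-1,0]$, while the points
$y_i=\gamma_i(\omega)$ are distinct for arbitrarily small $\omega\in(0,1]$.

The restrictions of $\gamma_1$ and $\gamma_2$ to $[-1,1+\omega]$ have the same points
$p$ and $o$, and so they define the same kernel $T$. The pair $(o,y_i)$ has zero excess
with respect to the restriction of $\gamma_i$. By Lemma \ref{transport},
\[
\He(\mu^{y_1}_t,\mu^{y_2}_t)\le\He(\mu^{y_1}_t,T^o)+\He(\mu^{y_2}_t,T^o)\le C\sqrt\omega
\qquad\text{for all }0<t\le1.
\]
Choose $\omega$ with $C\sqrt\omega\le\frac12$ and $y_1\ne y_2$, and let
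$f=\min\{d_{y_1},1\}$. Lemma \ref{converse} gives
$|H_tf(y_1)-H_tf(y_2)|\le e^t\sqrt{8t}$. Letting $t\to0$, we find $f(y_2)=f(y_1)=0$,
which contradicts $y_1\ne y_2$.
\end{proof}

\subsection{Tangent cones}

\begin{proof}[Proof of Theorem \ref{cones}]
Let $r_j\downarrow0$ be the common sequence of scales, and fix $r>0$. For large $j$,
Theorem \ref{main} applies with radius $rr_j$. Divide the resulting inequality by $r_j$
and let $j\to\infty$. The left side converges to the required distance, because pointed
Gromov-Hausdorff convergence of proper geodesic spaces implies convergence of the
pointed balls of each fixed radius.
\end{proof}

\begin{thebibliography}{AGS15}

\bibitem[AGS14]{AGS14} L.~Ambrosio, N.~Gigli and G.~Savar\'e, \emph{Metric measure
spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. \textbf{163}
(2014), 1405--1490.

\bibitem[AGS15]{AGS15} L.~Ambrosio, N.~Gigli and G.~Savar\'e, \emph{Bakry-\'Emery
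curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab.
\textbf{43} (2015), 339--404.

\bibitem[BBG94]{BBG94} P.~B\'erard, G.~Besson and S.~Gallot, \emph{Embedding Riemannian
manifolds by their heat kernel}, Geom. Funct. Anal. \textbf{4} (1994), 373--398.

\bibitem[BGL14]{BGL14} D.~Bakry, I.~Gentil and M.~Ledoux, \emph{Analysis and geometry of
Markov diffusion operators}, Springer, 2014.

\bibitem[BS20]{BS20} E.~Bru\`e and D.~Semola, \emph{Constancy of the dimension for
$\RCD(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math.
\textbf{73} (2020), 1141--1204.

\bibitem[CK26]{CK26} B.~Chow and R.~Koirala, \emph{The Fisher metric of the Ricci flow
heat kernel}, arXiv:2608.14478.

\bibitem[CN12]{CN12} T.~H.~Colding and A.~Naber, \emph{Sharp H\"older continuity of
tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of
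Math. \textbf{176} (2012), 1173--1229.

\bibitem[D25]{D25} Q.~Deng, \emph{H\"older continuity of tangent cones in $\RCD(K,N)$
spaces and applications to nonbranching}, Geom. Topol. \textbf{29} (2025), 1037--1114;
arXiv:2009.07956.

\bibitem[EKS15]{EKS15} M.~Erbar, K.~Kuwada and K.-T.~Sturm, \emph{On the equivalence of
the entropic curvature-dimension condition and Bochner's inequality on metric measure
spaces}, Invent. Math. \textbf{201} (2015), 993--1071; arXiv:1303.4382.

\bibitem[G15]{G15} N.~Gigli, \emph{On the differential structure of metric measure
spaces and applications}, Mem. Amer. Math. Soc. \textbf{236} (2015), no.~1113.

\bibitem[GM14]{GM14} N.~Gigli and C.~Mantegazza, \emph{A flow tangent to the Ricci flow
via heat kernels and mass transport}, Adv. Math. \textbf{250} (2014), 74--104.

\bibitem[GT21]{GT21} N.~Gigli and L.~Tamanini, \emph{Second order differentiation
formula on $\RCD^*(K,N)$ spaces}, J. Eur. Math. Soc. \textbf{23} (2021), 1727--1795.

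\bibitem[JLZ16]{JLZ16} R.~Jiang, H.~Li and H.~Zhang, \emph{Heat kernel bounds on metric
measure spaces and some applications}, Potential Anal. \textbf{44} (2016), 601--627.

\bibitem[KKK22]{KKK22} V.~Kapovitch, M.~Kell and C.~Ketterer, \emph{On the structure of
RCD spaces with upper curvature bounds}, Math. Z. \textbf{301} (2022);
arXiv:1908.07036.

\bibitem[KL18]{KL18} V.~Kapovitch and N.~Li, \emph{On dimensions of tangent cones in
limit spaces with lower Ricci curvature bounds}, J. Reine Angew. Math. \textbf{742}
(2018), 263--280.

\bibitem[LS21]{LS21} G.~Luise and G.~Savar\'e, \emph{Contraction and regularizing
properties of heat flows in metric measure spaces}, Discrete Contin. Dyn. Syst. Ser. S
\textbf{14} (2021), 273--297; arXiv:1904.09825.

\bibitem[LW26]{LW26} Y.~Li and B.~Wang, \emph{On the tangent flows of noncollapsed Ricci
flow limit spaces}, arXiv:2610.05204.

\bibitem[MN19]{MN19} A.~Mondino and A.~Naber, \emph{Structure theory of metric measure
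spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. \textbf{21} (2019),
1809--1854.

\bibitem[RS14]{RS14} T.~Rajala and K.-T.~Sturm, \emph{Non-branching geodesics and
optimal maps in strong $\CD(K,\infty)$-spaces}, Calc. Var. Partial Differential
Equations \textbf{50} (2014), 831--846.

\bibitem[S06]{S06} K.-T.~Sturm, \emph{On the geometry of metric measure spaces. II},
Acta Math. \textbf{196} (2006), 133--177.

\bibitem[W10]{W10} F.-Y.~Wang, \emph{Harnack inequalities on manifolds with boundary and
applications}, J. Math. Pures Appl. \textbf{94} (2010), 304--321.

\end{thebibliography}

\end{document}
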